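\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\R{\mathbb{R}}
\def\F{\mathcal F}
\def\U{\mathcal U}
\def\PucP{\mathcal M^+}
\def\PucM{\mathcal M^-}
\def\ep{\varepsilon}
\def\fm{\mathfrak m}
\def\1{\mathbf 1}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\dist{dist}

\title[Fractal optimal shapes for Pucci's operator]{Failure of the Faber--Krahn inequality and fractal optimal shapes for Pucci's operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J60; 35P30; 35D40; 49Q10; 28A78}
\keywords{Fully nonlinear elliptic equations; principal eigenvalue; Faber--Krahn inequality; logistic equation; Hausdorff dimension}

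\begin{document}

\begin{abstract}
The principal eigenvalue is the survival threshold for fully nonlinear logistic equations. We minimize it among sets of given volume. For Pucci's supremum operator, in every dimension $N\geq2$ and for all ellipticity constants $\lambda<\Lambda$, we prove that the ball is not a minimizer, not even locally among smooth convex domains. Minimizers exist in a natural class of measurable sets, and each of them has infinite perimeter and a boundary of Hausdorff dimension larger than $N-1$. Among convex, homogeneous and rotationally invariant uniformly elliptic operators, only the functions of the Laplacian satisfy the Faber--Krahn inequality.
\end{abstract}

\maketitle

\section{Introduction}

Let $N\geq2$, $p>1$, and let $\Omega\subset\R^N$ be a bounded $C^2$ domain. The steady states of a population living in the habitat $\Omega$ are modeled by the logistic problem
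\begin{equation}\label{log}
\left\{\begin{array}{cl}
\F(D^2u)+\mu u=k(x)u^p & \mbox{in }\ \Omega\\
u>0 & \mbox{in }\ \Omega\\
u=0 & \mbox{on }\ \partial\Omega,
\end{array}\right.
\end{equation}
where $\F$ is uniformly elliptic and positively homogeneous of degree one. Birindelli, Galise and Leoni \cite{BGL} proved that, when $k$ is continuous and lies between two positive constants, \eqref{log} is solvable exactly when $\mu$ exceeds the principal eigenvalue
$$
\lambda_1^+(\Omega)=\sup\{\mu\in\R\,:\ \F(D^2\psi)+\mu\psi\leq0\ \mbox{in $\Omega$ for some }\psi>0\}.
$$
If $k$ vanishes on a sanctuary $\Omega_0$, the range becomes $\lambda_1^+(\Omega)<\mu<\lambda_1^+(\Omega_0)$. Hence the geometry enters the existence theory only through $\lambda_1^+$, and the most favorable habitat of a given volume is found by solving
\begin{equation}\label{min}
\fm:=\inf\left\{|\Omega|^{2/N}\lambda_1^+(\Omega)\,:\ \Omega\ \mbox{is a bounded $C^2$ domain}\right\}.
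\end{equation}

For $\F(D^2u)=\Delta u$, the theorem of Faber and Krahn says that the infimum is attained by balls, and this minimum is quantitatively stable \cite{BDV}. Hamel, Nadirashvili and Russ \cite{HNR} extended symmetrization to nonsymmetric operators whose principal part is in divergence form. In nondivergence form, Berestycki, Nirenberg and Varadhan \cite{BNV} proved a lower bound $c|\Omega|^{-2/N}$ with a constant which is not sharp; see also Cabr\'e \cite{Ca}. The basic case is Pucci's supremum operator $\PucP$, whose eigenvalue is the least principal eigenvalue of the operators $\tr(A(x)D^2\cdot)$ with $\lambda I\leq A(x)\leq\Lambda I$.

The Faber--Krahn problem for $\PucP$ was considered by Birindelli and Leoni \cite{BL}. They computed the eigenvalue on a family of plane domains and found that, at fixed area, the most symmetric one is the best. Crasta and Fragal\`a \cite{CF} obtained a Brunn--Minkowski inequality for a class of operators containing the infimum operator $\PucM$. To our knowledge, it has remained open whether the ball solves \eqref{min} for Pucci's operators.

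We show that it does not, and we describe what replaces it. The first theorem says that the ball loses its stability as soon as $\PucP$ is not a multiple of the Laplacian.

\begin{theorem}\label{ball}
Let $\F=\PucP$ with $\lambda<\Lambda$. For every real spherical harmonic $Y\not\equiv0$ of sufficiently large degree, there exist $c>0$ and a smooth function $R(t,\omega)=1+tY(\omega)+O(t^2)$ such that the domains $\Omega_t=\{r\omega:\ |\omega|=1,\ 0\leq r<R(t,\omega)\}$ satisfy
$$
|\Omega_t|^{2/N}\lambda_1^+(\Omega_t)\leq|B_1|^{2/N}\lambda_1^+(B_1)-ct^2\qquad\mbox{for all small }t.
$$
In particular, the Faber--Krahn inequality fails among smooth uniformly convex domains arbitrarily close to the ball.
\end{theorem}

To find the minimizers we have to leave the class of smooth domains. For $\mu>0$, let $\U_\mu$ be the set of bounded upper semicontinuous functions $u:\R^N\to[0,\infty)$, $u\not\equiv0$, such that
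\begin{equation}\label{sub}
\F(D^2u)+\mu u\geq0\quad\mbox{in }\R^N
\end{equation}
in the viscosity sense. For a measurable set $E$ with $0<|E|<\infty$, we put
$$
\lambda_*(E)=\inf\{\mu>0\,:\ \mbox{some $u\in\U_\mu$ vanishes a.e. outside $E$}\},
$$
with $\inf\emptyset=+\infty$. This is in the spirit of the definition through subsolutions in \cite{BR}, and it coincides with $\lambda_1^+$ on bounded $C^2$ domains (Lemma \ref{support}). We call $E$ \emph{optimal} if $|E|^{2/N}\lambda_*(E)=\fm$. The ellipticity and homogeneity hypotheses \eqref{F1} and \eqref{F2} are stated in Section 2.

\begin{theorem}\label{exist}
Assume \eqref{F1} and \eqref{F2}.
\begin{enumerate}
\item One has $|E|^{2/N}\lambda_*(E)\geq\fm>0$ whenever $0<|E|<\infty$.
\item Optimal sets exist. Every minimizing sequence $\Omega_j$ for \eqref{min} with $|\Omega_j|=1$ satisfies, up to translations and to a subsequence, $|\Omega_j\triangle E|\to0$ for some optimal set $E$.
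\item Every optimal set is bounded, up to a null set.
\end{enumerate}
\end{theorem}

Our main result is that the optimal sets are fractal. It holds for every operator such that
\begin{equation}\label{F3}\tag{F3}
\F(X)>0\quad\mbox{whenever }\ \tr X=0\ \mbox{ and }\ X\neq0,
\end{equation}
and in particular for $\PucP$ with any $\lambda<\Lambda$. We measure the flatness of a set by
$$
\beta_E(x,r)=r^{-N}\inf_H|(E\triangle H)\cap B_r(x)|,
$$
where $H$ ranges over the half spaces with $x\in\partial H$. We denote by $\Gamma(E)$ the closed set of the points $x$ such that $0<|E\cap B_r(x)|<|B_r|$ for all $r>0$. It is contained in the topological boundary of every set which agrees a.e. with $E$.

\begin{theorem}\label{fractal}
Assume \eqref{F1}, \eqref{F2} and \eqref{F3}. There exist positive constants $\ep_0,r_0,\sigma$, depending only on $N$ and $\F$, such that every optimal set $E$ with $|E|=1$ satisfies
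\begin{equation}\label{nonflat}
\beta_E(x,r)\geq\ep_0\qquad\mbox{for all }x\in\R^N,\ 0<r\leq r_0.
\end{equation}
In every open ball $B$ which meets $\Gamma(E)$, the set $E$ has infinite perimeter and
$$
\dim_{\mathcal H}\big(\Gamma(E)\cap B\big)\geq N-1+\sigma.
$$
In particular no Lipschitz domain is optimal, and the perimeters diverge along every minimizing sequence of unit volume.
\end{theorem}

\begin{corollary}\label{lap}
Let $\F$ be convex and rotationally invariant, and assume \eqref{F1} and \eqref{F2}. Then balls attain the infimum \eqref{min} if and only if $\F(X)$ is a function of $\tr X$.
\end{corollary}

For problem \eqref{log} with $\F=\PucP$, $\lambda<\Lambda$ and $k\equiv1$, the conclusion is the following. Some habitat of volume $V$ carries a steady state if and only if $\mu>\fm V^{-2/N}$. This threshold is strictly below the one of the ball, and the perimeter of any viable habitat tends to infinity as $\mu$ decreases to it. We do not determine $\fm$ or the exact dimension of $\Gamma(E)$, and we do not know whether optimal sets are open.

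The mechanism behind Theorem \ref{fractal} is the barrier of Lemma \ref{bump}. Under \eqref{F3} there are subsolutions in a half space which are less singular than the Poisson kernel. Such anomalous boundary exponents are well known, see Miller \cite{Mi}, Leoni \cite{Le} and Armstrong, Sirakov and Smart \cite{ASS}. We use them to show that a tiny bump on a flat piece of boundary pays for a dent of much larger volume. The principle that uniformly nonflat sets have large dimension is due to Bishop and Jones \cite{BJ} and David \cite{Da}; we prove the version for measurable sets that we need. The boundedness of optimal sets is obtained by a nonvariational counterpart of the truncation argument of Bucur \cite{Bu}.

Section 2 collects the hypotheses and the tools. In Section 3 we prove Theorem \ref{ball}, and we show that the Faber--Krahn inequality also fails for $\PucM$ when $\Lambda/\lambda$ is large. Section 4 contains the proof of Theorem \ref{exist}, and Section 5 those of Theorem \ref{fractal} and Corollary \ref{lap}.

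\section{Maximum principles and preliminaries}

\subsection{Hypotheses and notations}
The operator $\F$ is defined on the space $\mathcal S_N$ of symmetric matrices. We always assume that, for some $0<\lambda\leq\Lambda$,
\begin{equation}\label{F1}\tag{F1}
\lambda\tr P\leq\F(X+P)-\F(X)\leq\Lambda\tr P\qquad\forall X,P\in\mathcal S_N,\ P\geq0,
\end{equation}
\begin{equation}\label{F2}\tag{F2}
\F(tX)=t\F(X)\qquad\forall t\geq0,\ X\in\mathcal S_N.
\end{equation}
Pucci's operators $\PucP(X)$ and $\PucM(X)$ are the supremum and the infimum of $\tr(AX)$ over $\lambda I\leq A\leq\Lambda I$. In terms of the eigenvalues $e_i(X)$,
$$
\mathcal M^\pm(X)=\frac{\Lambda+\lambda}2\tr X\pm\frac{\Lambda-\lambda}2\sum_i|e_i(X)|,
$$
so that $\PucP$ satisfies \eqref{F3} if $\lambda<\Lambda$. By \eqref{F1}, $\PucM(X-X')\leq\F(X)-\F(X')\leq\PucP(X-X')$.

Differential inequalities are understood in the viscosity sense. We write $x=(x',x_N)$ and $B_r^+=B_r\cap\{x_N>0\}$, and $\mathbf e$ is the last vector of the canonical basis. We will glue subsolutions by the following rule, which is immediate from the definition.

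\smallskip
\noindent{\bf (G)} \emph{An upper semicontinuous function $v\geq0$ satisfies \eqref{sub} at a point $x_0$ if $v(x_0)=0$. It also does so if, near $x_0$, there is a subsolution $w\leq v$ with $w(x_0)=v(x_0)$.}

\subsection{Maximum principles and estimates}
If $u$ is upper semicontinuous, $v$ is continuous, $\F(D^2u)+\mu u\geq0$ and $\F(D^2v)+\mu'v\leq0$, then
\begin{equation}\label{diff}
\PucP(D^2(u-v))\geq\mu'v-\mu u,
\end{equation}
see \cite[Proposition 8]{BGL}. Let $\mu_0=\min\{1,\lambda\}$.

\begin{lemma}\label{comp}
Let $0\leq\mu\leq\mu_0$ and let $G\subset B_1$ be open. If $z\in C(\overline G)$ and $\PucP(D^2z)+\mu z\geq0$ in $G$, then $z\leq2\max_{\partial G}z^+$. If $G$ is a Lipschitz domain, the Dirichlet problem for $\F(D^2h)+\mu h=0$ in $G$, with continuous nonnegative data, has a nonnegative solution $h\in C(\overline G)$.
\end{lemma}

\begin{proof}
The function $b=2-|x|^2$ satisfies $\PucP(D^2b)+\mu b<0$, so $z/b$ has no positive interior maximum. This is the first assertion. For $g\in C(\overline G)$, the Dirichlet problem for $\F(D^2h)=-\mu g$ is uniquely solvable, because $G$ satisfies a uniform exterior cone condition \cite{CKLS}. By comparison with multiples of $1-|x|^2$, the map $g\mapsto h$ is a contraction of constant $\mu/(2N\lambda)$. Its fixed point is nonnegative by the first assertion applied to $-h$.
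\end{proof}

The local maximum principle \cite[Theorem 4.8]{CC} states that, if $u\geq0$ and $f$ are bounded and continuous and $\PucP(D^2u)\geq-f$ in $B_r(x)$, then for every $q>0$
\begin{equation}\label{lmp}
u(x)\leq C_q\Big(r^{-N}\int_{B_r(x)}u^q\Big)^{1/q}+C_q\,r\|f\|_{L^N(B_r(x))},
\end{equation}
with $C_q=C_q(N,\lambda,\Lambda)$. For $f=0$ it extends to upper semicontinuous functions by sup-convolution.

A zero order term can be removed by adding a variable. Indeed, if $u$ is a subsolution or a solution of $\F(D^2u)+\mu u=0$, then $e^{t\sqrt{\mu/\lambda}}u(x)$ is a subsolution or a solution for the operator $\F(D_x^2\cdot)+\lambda\partial_{tt}$, which satisfies \eqref{F1} in $\R^{N+1}$. Thus, in balls of radius $r$ with $\mu r^2\leq1$, nonnegative solutions obey the Harnack inequality, and the functions of $\U_\mu$ obey \eqref{lmp} with $f=0$. In particular, there is $C_0=C_0(N,\lambda,\Lambda)$ such that
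\begin{equation}\label{dens}
u(x)\leq C_0\,\frac{|\{u>0\}\cap B_r(x)|}{r^N}\,\sup_{B_r(x)}u\qquad\mbox{if }u\in\U_\mu,\ \mu r^2\leq1.
\end{equation}

We also need Cabr\'e's form \cite{Ca} of the Alexandrov--Bakelman--Pucci estimate. If $\PucP(D^2\zeta)=-f\leq0$ in a bounded smooth domain $O$ and $\zeta=0$ on $\partial O$, then
\begin{equation}\label{abp}
0\leq\zeta\leq C_1|O|^{1/N}\|f\|_{L^N},\qquad C_1=C_1(N,\lambda,\Lambda).
\end{equation}
It follows by extending $\zeta$ by zero and applying \eqref{lmp} at a maximum point, with $q=1$ and $r^N$ a large multiple of $|O|$.

\begin{lemma}\label{compact}
Every sequence of continuous functions $u_j\in\U_1$ with $u_j\leq1$ has a subsequence which converges almost everywhere.
\end{lemma}

\begin{proof}
We have $\PucP(D^2u_j)\geq-1$. We use the one-sided $W^{2,\ep}$ estimate, see \cite[Lemma 7.8]{CC} or \cite[Proposition 3.1]{ASiS}. It gives, for each $\eta>0$, a number $L$ independent of $j$ with the following property: at all points of $B_{1/2}$ outside a set of measure at most $\eta$, $u_j$ is touched from above, in the whole of $B_1$, by a paraboloid of opening $L$.

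Since $0\leq u_j\leq1$, the slopes of these paraboloids are bounded in terms of $L$. So $u_j$ is Lipschitz on the contact set, uniformly in $j$, and it lies within $\eta$, in $L^1(B_{1/2})$, of a fixed bounded set of Lipschitz functions. Hence $\{u_j\}$ is precompact in $L^1(B_{1/2})$ and, by translation, in $L^1_{\rm loc}(\R^N)$.
\end{proof}

\subsection{Principal eigenvalues}
Let $\Omega$ be a bounded $C^2$ domain. We recall from \cite{BD,QS} that $\lambda_1^+(\Omega)>0$, and that there is a positive eigenfunction $\phi_\Omega\in C(\overline\Omega)$ vanishing on $\partial\Omega$, unique once we require $\max\phi_\Omega=1$. Moreover $\F(D^2\cdot)+\mu$ satisfies the maximum principle in $\Omega$ for $\mu<\lambda_1^+(\Omega)$. Extended by zero, $\phi_\Omega$ belongs to $\U_{\lambda_1^+(\Omega)}$ by (G). Both $\lambda_1^+$ and $\lambda_*$ are homogeneous of degree $-2$ under dilations.

\begin{lemma}\label{support}
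Let $\Omega$ be a bounded $C^2$ domain.
\begin{enumerate}
\item If $u\in\U_\mu$ has compact support in $\Omega$, then $\lambda_1^+(\Omega)\leq\mu$.
\item For every compactly supported $u\in\U_\mu$ one has $\mu\,|\supp u|^{2/N}\geq\fm>0$.
\item $\lambda_*(\Omega)=\lambda_1^+(\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $t=\max u/\phi_\Omega>0$ be attained at $x_0$. The function $u-t\phi_\Omega$ has a zero maximum at $x_0$, and \eqref{diff} gives $0\geq(\lambda_1^+(\Omega)-\mu)u(x_0)$.

(2) Since $N\geq2$, every compact set $K$ is contained in bounded smooth domains $O$ with $|O\setminus K|$ arbitrarily small. So the first inequality follows from (1). Applying \eqref{dens} to $\phi_\Omega$ at a maximum point, with $r=\lambda_1^+(\Omega)^{-1/2}$, we get $\fm\geq C_0^{-2/N}$.

(3) The eigenfunction shows that $\lambda_*(\Omega)\leq\lambda_1^+(\Omega)$. If $u\in\U_\mu$ vanishes a.e. outside $\Omega$, then $\supp u\subset\overline\Omega$ by \eqref{dens}. By (1), $\mu\geq\lambda_1^+(\Omega^\delta)$, where $\Omega^\delta=\{\dist(\cdot,\Omega)<\delta\}$ and $\delta$ is small. By the global H\"older estimates, a subsequence of $\phi_{\Omega^\delta}$ converges uniformly, as $\delta\to0$, to a nontrivial nonnegative Dirichlet eigenfunction in $\Omega$ with eigenvalue at most $\mu$. The maximum principle yields $\mu\geq\lambda_1^+(\Omega)$.
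\end{proof}

\section{Nonoptimality of the ball}

A perturbation of amplitude $t$ and frequency $\nu$ has a cost of order $t^2\nu$, as for the Laplacian. However, by tilting the direction of fast diffusion near the boundary, one gains a term of order $t^2\nu^2$.

\begin{proof}[Proof of Theorem \ref{ball}]
Let $\mu=\lambda_1^+(B_1)$. We use polar coordinates $x=r\omega$, and we denote by $\langle\cdot\rangle$, $\nabla_S$ and $\Delta_S$ the mean value, the gradient and the Laplacian on the unit sphere. We may assume that $\langle Y^2\rangle=1$. If $m\geq1$ is the degree of $Y$ and $\nu^2=m(m+N-2)$, then $\langle Y\rangle=0$ and $\langle|\nabla_SY|^2\rangle=\nu^2$.

\smallskip
\noindent{\bf Step 1:} {\it The linearized equation.}

The eigenfunction of the ball is a radial function $U(r)$ by uniqueness, and it is of class $C^2$ by the Evans--Krylov theorem. The equation gives $U''<0$ at every critical point in $[0,1)$, the origin included. Together with Hopf's lemma, this shows that $U'<0$ in $(0,1]$. We normalize $U'(1)=-1$. Set $a(r)=\Lambda$ where $U''(r)>0$ and $a(r)=\lambda$ elsewhere. Then $LU=0$, where
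$$
L\phi=\lambda\Delta\phi+(a-\lambda)D^2\phi(\omega,\omega)+\mu\phi
=a\phi_{rr}+\lambda\Big(\frac{N-1}r\phi_r+\frac{\Delta_S\phi}{r^2}\Big)+\mu\phi.
$$
We have $a=\lambda$ near $r=0$, and $U''(1)=\ell:=\lambda(N-1)/\Lambda>0$. We continue $U$ beyond $r=1$ as a solution with $a=\Lambda$, and we fix $d\in(0,1/4)$ such that $U''>0>U'$ in $[1-2d,1+d]$. In this interval $U$ is smooth and
$$
q(r):=U''(r)-U'(r)/r>0,\qquad q(1)=1+\ell.
$$

Let $w=W(r)Y(\omega)$ solve $Lw=0$ a.e. in $B_{1+d}$. Precisely, near the origin $W$ is a positive multiple of the Bessel function $r^{1-N/2}J_{m-1+N/2}(r\sqrt{\mu/\lambda})$, so that $w$ is smooth there, and $W$ is continued as a $C^{1,1}$ solution of
$$
aW''+\lambda\frac{N-1}rW'=\Big(\frac{\lambda\nu^2}{r^2}-\mu\Big)W.
$$
If $\lambda\nu^2>\mu$, this equation keeps $W$ and $W'$ positive in $(0,1]$. We normalize $W(1)=1$. The functions $s\mapsto W(1+s/\nu)$ take values in $(0,1]$ for $-2d\nu\leq s\leq0$. Their limits as $\nu\to\infty$ are bounded solutions of $\Lambda y''=\lambda y$ in $(-\infty,0]$ with $y(0)=1$. Hence
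\begin{equation}\label{layer}
W(1+s/\nu)\to e^{\kappa s}\quad\mbox{in }C^1_{\rm loc}((-\infty,0]),\qquad\kappa=\sqrt{\lambda/\Lambda}.
\end{equation}
In particular $W'(1)=O(\nu)$.

\smallskip
\noindent{\bf Step 2:} {\it Construction of a subsolution.}

Fix a smooth function $\chi(r)$, with $0\leq\chi\leq1$, $\chi=0$ for $r\leq1-2d$ and $\chi=1$ for $r\geq1-d$. Put
$$
\xi=\frac\chi q\Big(\frac Wr\Big)'\nabla_SY,\qquad
g(r)=(\Lambda-\lambda)\frac{2\chi-\chi^2}q\Big[\Big(\frac Wr\Big)'\Big]^2\geq0,
$$
both being zero for $r\leq1-2d$. The function $|\nabla_SY|^2$ is a finite sum of spherical harmonics. Solving one ordinary Cauchy problem for each of them, we find a smooth function $z$ such that
$$
Lz=-g\,|\nabla_SY|^2\ \mbox{ in }\overline B_{1+d},\qquad z=0\ \mbox{ in }B_{1-2d}.
$$
Let
$$
u_t=U+tw+t^2(z+1),\qquad n_t=\frac{\omega+t\xi}{\sqrt{1+t^2|\xi|^2}}.
$$
Since $\xi\perp\omega$, $n_t$ is a unit vector, and
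$$
D^2U(\omega,\xi)=0,\qquad D^2U(\xi,\xi)-|\xi|^2U''=-q|\xi|^2,\qquad D^2w(\omega,\xi)=(W/r)'\,\nabla_SY\cdot\xi.
$$
Therefore, for fixed $Y$ and uniformly as $t\to0$,
\begin{align*}
(a-\lambda)\big[D^2u_t(n_t,n_t)-D^2u_t(\omega,\omega)\big]
&=(\Lambda-\lambda)t^2\big[2(W/r)'\,\nabla_SY\cdot\xi-q|\xi|^2\big]+O(|t|^3)\\
&=t^2g\,|\nabla_SY|^2+O(|t|^3).
\end{align*}
The matrix $\lambda I+(a-\lambda)n_t\otimes n_t$ is admissible in the definition of $\PucP$. So, for small $t$,
$$
\PucP(D^2u_t)+\mu u_t\geq Lu_t+t^2g\,|\nabla_SY|^2+O(|t|^3)=\mu t^2+O(|t|^3)\geq0\quad\mbox{a.e. in }B_{1+d}.
$$
As $u_t\in C^{1,1}$, the inequality holds in the viscosity sense by Bony's maximum principle \cite{Li}.

By the implicit function theorem, $\Omega_t:=\{x\in B_{1+d}:u_t(x)>0\}$ is of the form $\{r<R(t,\omega)\}$, where $R$ is smooth and
$$
R=1+tY+t^2\Big[\Big(\frac\ell2+W'(1)\Big)Y^2+z(1,\omega)+1\Big]+O(|t|^3).
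$$
The function $u_t$ violates the maximum principle in $\Omega_t$, whence $\lambda_1^+(\Omega_t)\leq\mu$.

\smallskip
\noindent{\bf Step 3:} {\it The volume decreases.}

Let $Z(r)=\langle z(r,\cdot)\rangle$. We have
\begin{equation}\label{vol}
\frac{|\Omega_t|}{|B_1|}=\langle R^N\rangle=1+Nt^2\Big[Z(1)+W'(1)+\frac{N+1+\ell}2\Big]+O(|t|^3).
\end{equation}
From $LZ=-\nu^2g$ and $LU=0$ we get $\Lambda\big(r^\ell(UZ'-U'Z)\big)'=-\nu^2r^\ell Ug$ in $[1-2d,1]$, and so
$$
Z(1)=-\frac{\nu^2}\Lambda\int_{1-2d}^1r^\ell Ug\,dr.
$$
We substitute $r=1+s/\nu$. By \eqref{layer} and Fatou's lemma,
$$
\liminf_{\nu\to\infty}\int_{1-2d}^1r^\ell Ug\,dr\geq\frac{\Lambda-\lambda}{1+\ell}\int_{-\infty}^0|s|\,\kappa^2e^{2\kappa s}\,ds=\frac{\Lambda-\lambda}{4(1+\ell)}>0.
$$
Since $W'(1)=O(\nu)$, the bracket in \eqref{vol} is negative for all large $m$. This proves the theorem.
\end{proof}

The operator $\PucM$ does not satisfy \eqref{F3}, and for it we only treat large ellipticity ratios.

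\begin{proposition}
Let $\F=\PucM$. If $\Lambda/\lambda$ is sufficiently large, there is a spherical shell $A$ such that $|A|^{2/N}\lambda_1^+(A)<|B_1|^{2/N}\lambda_1^+(B_1)$.
\end{proposition}

\begin{proof}
We may assume that $\Lambda=1$ and $\lambda\leq1/4$. The constants $C$ below depend only on $N$. For $\psi=e^{-cr^2}$ with $c=(N-1)/(4\lambda)$, we have in $B_1$
$$
\PucM(D^2\psi)\leq\lambda\psi''+(N-1)\psi'/r\leq\big(4\lambda c^2-2(N-1)c\big)\psi.
$$
Hence $\lambda_1^+(B_1)\geq(N-1)^2/(4\lambda)$.

In $A=\{|r-1|<\sqrt\lambda\}$ let $u=\varphi((r-1)/\sqrt\lambda)$, with $\varphi(s)=(1-s^2)^3$. Then
$$
\PucM(D^2u)\geq(\varphi'')^+-\lambda^{-1}(\varphi'')^--2(N-1)\lambda^{-1/2}|\varphi'|\geq-C\lambda^{-1}\varphi.
$$
The last inequality is clear away from $s=\pm1$. Near these points it follows from $\varphi''\geq0$, $|\varphi'|^2\leq C\varphi\varphi''$ and Young's inequality. Thus $|A|^{2/N}\lambda_1^+(A)\leq C\lambda^{1/N}\lambda^{-1}$, and it suffices to take $\lambda$ small.
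\end{proof}

\section{Existence of optimal sets}

Let $u\in\U_1$ satisfy $\sup u=1$ and $|\{u>0\}|\leq V<\infty$. By \eqref{dens},
\begin{equation}\label{unit}
u(x)\leq C_0\,|\{u>0\}\cap B_1(x)|.
\end{equation}
So $u$ tends to zero at infinity, the sets $\{u\geq a\}$ are compact for $a>0$, and after a translation $u(0)=1$. The next lemma discards the region where $u$ is small, at a small cost in the eigenvalue.

\begin{lemma}\label{trunc}
There is $\delta_0=\delta_0(N,\lambda,\Lambda,V)>0$ with the following property. Let $u$ be as above, let $0<4a\leq b\leq1$, and suppose that $|\{a\leq u\leq b\}|<\delta_0$. Then some $w\in\U_{1+4a/b}$ is supported in $\{u\geq a\}\cap\overline B_R$, where $R=4C_0V/a$. In particular,
\begin{equation}\label{mass}
|\{u\geq a\}\cap\overline B_R|\geq\Big(\frac{\fm}{1+4a/b}\Big)^{N/2}.
\end{equation}
\end{lemma}

\begin{proof}
Define $\delta_0$ by $C_1((V+1)\delta_0)^{1/N}=1/2$. Choose a bounded smooth domain $O\supset\{u\geq a\}$ with $|O|\leq V+1$, an open set $T\supset\{a\leq u\leq b\}$ with $|T|<\delta_0$, and nonnegative functions $f_n\in C_c^\infty(T)$ increasing to $\1_T$. Let $\zeta_n\in C^2(O)\cap C(\overline O)$ solve
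$$
\PucP(D^2\zeta_n)=-f_n\ \mbox{ in }O,\qquad\zeta_n=0\ \mbox{ on }\partial O.
$$
The sequence $\zeta_n$ is nondecreasing, and $0\leq\zeta_n\leq1/2$ by \eqref{abp}. The functions $z_n=u-a-2a\zeta_n$ satisfy $u-2a\leq z_n\leq u-a$ and
$$
\F(D^2z_n)+z_n\geq-2a+2af_i\quad\mbox{in $O$, for }n\geq i.
$$
They decrease to an upper semicontinuous function $z$. By stability $z$ satisfies the same inequality for each $i$, that is,
$$
\F(D^2z)+z\geq-2a+2a\1_T\quad\mbox{in }O.
$$
If $z(x)>0$ and $x\notin T$, then $u(x)>b$, so that $z(x)>b/2$ and $2a\leq(4a/b)z(x)$. Consequently, by (G), the function $z^+$ extended by zero belongs to $\U_{1+4a/b}$. It is supported in $\{u\geq a\}$, and $z(0)\geq1-2a>0$.

Let $D$ be the component of the open set $\{x:\dist(x,\{u\geq a\})<1\}$ which contains the origin. Since $z^+$ vanishes near $\partial D$, also $w=z^+\1_D$ belongs to $\U_{1+4a/b}$. By \eqref{unit}, $|\{u>0\}\cap B_2(x)|\geq a/C_0$ for every $x\in D$. So $D$ contains at most $C_0V/a$ points at mutual distances at least $4$ and, being connected, it lies in $\overline B_R$. Finally, \eqref{mass} follows from Lemma \ref{support}.
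\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $V_0=\fm^{N/2}$.

\smallskip
\noindent{\bf Step 1:} {\it Approximation by smooth domains.}

Let $u\in\U_\mu$ vanish a.e. outside $E$. After a dilation we may assume $\mu=1$, and we normalize $u$ as above. Fix $b\in(0,1]$ such that $|\{0<u\leq b\}|<\delta_0$, and apply Lemma \ref{trunc} with $a\to0$. We enclose the supports of the resulting functions in smooth domains of almost the same measure, and use Lemma \ref{support}(1). Scaling back and letting $\mu\to\lambda_*(E)$, we obtain, whenever $\lambda_*(E)<\infty$, bounded smooth domains $\Omega_j$ with
$$
|\Omega_j\setminus E|\to0,\qquad\limsup\lambda_1^+(\Omega_j)\leq\lambda_*(E).
$$
Since $|\Omega_j|^{2/N}\lambda_1^+(\Omega_j)\geq\fm$, this proves (1). It also shows that, if $E$ is optimal,
\begin{equation}\label{approx}
|\Omega_j\triangle E|\to0\qquad\mbox{and}\qquad\lambda_1^+(\Omega_j)\to\lambda_*(E).
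\end{equation}

\noindent{\bf Step 2:} {\it Compactness of minimizing sequences.}

Let $\Omega_j$ be a minimizing sequence of unit volume. Dilating by convergent factors, we may assume instead that $\lambda_1^+(\Omega_j)=1$ and $|\Omega_j|\to V_0$, with $|\Omega_j|\leq V:=V_0+1$. We translate $\Omega_j$ so that $u_j=\phi_{\Omega_j}$ satisfies $u_j(0)=1$. By Lemma \ref{compact}, along a subsequence $u_j\to u_\infty$ a.e. Let $E=\{u_\infty>0\}$. Almost every point of $E$ belongs to $\Omega_j$ for all large $j$. Hence $|E|\leq V_0$ and $|E\setminus\Omega_j|\to0$.

Fix $\eta\in(0,1)$ and an integer $n>V/\delta_0$. Put $b_i=(\eta/8)^i$ and $a_i=\eta b_i/4$ for $i=1,\dots,n$. The intervals $[a_i,b_i]$ are disjoint, so for each $j$ there is an $i$ such that $|\{a_i\leq u_j\leq b_i\}|<\delta_0$. By \eqref{mass}, with $R=4C_0V/a_n$,
$$
|\{u_j\geq a_n\}\cap\overline B_R|\geq(1+\eta)^{-N/2}V_0\qquad\mbox{for all }j.
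$$
Letting $j\to\infty$ and then $\eta\to0$, we get $|E|\geq V_0$. Thus $|E|=V_0$ and $|\Omega_j\triangle E|\to0$.

The upper relaxed limit $u(x)=\limsup_{j\to\infty,\,y\to x}u_j(y)$ belongs to $\U_1$, by \cite[Section 6]{CIL} and because $u(0)=1$. By \eqref{dens},
$$
u(x)\leq C_0r^{-N}|E\cap B_{2r}(x)|\qquad\mbox{for }r\leq1.
$$
So $u$ vanishes at the points where $E$ has density zero, hence a.e. outside $E$. Therefore $\lambda_*(E)\leq1$, and $E$ is optimal by (1).

\smallskip
\noindent{\bf Step 3:} {\it Boundedness.}

Let $E$ be optimal, with $|E|=V_0$, and apply Step 2 to the sequence in \eqref{approx}. The translations remain bounded, for otherwise the translated domains would converge locally in measure to the empty set. So the set found in Step 2 is a translate of $E$, and some $u\in\U_1$ vanishes a.e. outside $E$. By (1), $E=\{u>0\}$ up to a null set.

Normalize $u$ and fix $b$ as in Step 1. By \eqref{mass}, $|\{0<u<a\}|\leq V_0-V_0(1+4a/b)^{-N/2}$ for $a\leq b/4$. Hence $|\{0<u\leq a\}|\leq Ca$ for all $a>0$. Setting $s(R)=\sup_{|x|\geq R}u$, we deduce from \eqref{dens} that
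$$
s(R+\rho)\leq C'\rho^{-N}s(R)^2\qquad\mbox{for }0<\rho\leq1.
$$
Choose $R_0$ such that $s(R_0)\leq1/(2C')$, and let $R_{i+1}=R_i+2^{-i/N}$. By induction, $s(R_i)\leq2^{-i}/(2C')$. Since the sequence $R_i$ is bounded, $u$ has compact support.
\end{proof}

\begin{remark}
Let $\Omega$ be an arbitrary bounded domain, exhausted by smooth domains $\Omega_j$. By the Harnack inequality, suitable multiples of $\phi_{\Omega_j}$ converge along a subsequence to a positive solution in $\Omega$, and so $\lambda_1^+(\Omega_j)\downarrow\lambda_1^+(\Omega)$. Thus the infimum \eqref{min} does not change if all bounded domains are admitted. By Theorem \ref{exist}, any domain attaining it is an optimal set.
\end{remark}

\section{Irregularity of optimal sets}

In this section, except in the proof of Corollary \ref{lap}, we assume \eqref{F3}. By compactness and \eqref{F2}, there is $c_0>0$ such that
\begin{equation}\label{cone}
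|\tr X|\leq c_0|X|\quad\Longrightarrow\quad\F(X)\geq0,
\end{equation}
where $|X|^2=\tr X^2$. We call a constant universal if it depends only on $N,\lambda,\Lambda,c_0$. These parameters, as well as $\fm$, are not affected by a rotation of the coordinates.

By Lemma \ref{comp}, if $\mu\leq\mu_0$, a continuous function of $\U_\mu$ cannot vanish identically outside $B_1$. So the modifications made below inside $B_1$ never produce the zero function.

We first show that an exactly flat piece of boundary wastes a definite amount of volume.

\begin{lemma}\label{bump}
There is a universal $c_1>0$ with the following property. Let $\mu\leq\mu_0$, and let $h\in\U_\mu$ be continuous, with $h=0$ in $B_1\setminus B_1^+$ and $\F(D^2h)+\mu h=0$ in $B_1^+$. Then there is a continuous $v\in\U_\mu$ such that $v=h$ outside $B_1$ and
$$
|\supp v\cap B_1|\leq|B_1^+|-c_1.
$$
\end{lemma}

\begin{proof}
If $h\equiv0$ in $B_1$, we take $v=h$. Otherwise $h>0$ in $B_1^+$, and we may assume that $h(\mathbf e/2)=1$.

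\smallskip
\noindent{\bf Step 1:} {\it At a universal scale, $h$ is almost linear.}

Chains of Harnack inequalities give $h\leq Cx_N^{-\gamma}$ in $B_{3/4}^+$, with $C,\gamma>0$ universal. The local maximum principle with $q=1/(2\gamma)$ then gives $h\leq C$ in $B_{1/2}$. By Krylov's boundary estimate, see \cite[Theorem 1.1]{SS}, there are a number $A$ and universal constants $C$ and $\alpha>0$ such that
$$
|h(x)-Ax_N|\leq C|x|^{1+\alpha}\quad\mbox{in }B_{1/4}^+.
$$
The Harnack inequality and Hopf's barrier in $B_{1/4}(\mathbf e/4)$ bound $A$ from below by a positive universal constant. Hence, for $\eta<1/8$, the function $h_\eta(x)=h(\eta x)/(A\eta)$ satisfies
\begin{equation}\label{linear}
|h_\eta-x_N^+|\leq C_2\eta^\alpha\quad\mbox{in }\overline B_2,
\end{equation}
with $C_2$ universal.

\smallskip
\noindent{\bf Step 2:} {\it The barrier.}

The function $P(y)=y_N|y|^{-N}$ is harmonic for $y\neq0$. Its Hessian never vanishes, since
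$$
D^2P(y)\,y=-N\nabla P(y)=-N|y|^{-N}\big(\mathbf e-Ny_N\,y/|y|^2\big)\neq0.
$$
By continuity and homogeneity, we can fix a universal $s\in(0,1)$ such that
$$
\Psi(y)=y_N\big(|y|^{s-N}-1\big)
$$
satisfies $|\Delta\Psi|\leq\frac{c_0}2|D^2\Psi|$ and $|D^2\Psi|\geq c>0$ for $0<|y|\leq3$.

Next fix $\chi\in C_c^\infty(B_{1/2})$, with $\chi\geq0$ and $\chi(0)>0$. For $\rho\in(0,1/4)$, let
$$
\psi(x)=\Psi(x+\rho\mathbf e)-\chi(x)\qquad\mbox{in }Q=\overline B_2\cap\{x_N\geq-\rho/2\}.
$$
We take the $C^2$ norm of $\chi$ so small, independently of $\rho$, that $|\Delta\psi|\leq c_0|D^2\psi|$ in $Q$. By \eqref{cone} and the definition of $\Psi$,
$$
\F(D^2\psi)\geq0\ \mbox{ in }Q,\qquad\psi>0\ \mbox{ on }Q\cap\partial B_{1/2},\qquad\psi<0\ \mbox{ on }Q\cap\partial B_2.
$$
For $t>0$ consider the closed set
$$
K_t=\{x\in Q:\ x_N+t\psi(x)\geq0\}\cup\big(\overline{B_2^+}\setminus B_{1/2}\big).
$$
The substitution $x_N=t\tau$ and dominated convergence give
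\begin{align*}
\lim_{t\to0^+}\frac{|K_t|-|B_2^+|}t
&=\int_{|x'|<1/2}\psi(x',0)\,dx'+\int_{1/2<|x'|<2}\psi^+(x',0)\,dx'\\
&\leq\rho^s\int_{\R^{N-1}}(1+|y'|^2)^{\frac{s-N}2}\,dy'-\int_{\R^{N-1}}\chi(x',0)\,dx'.
\end{align*}
Since $0<s<1$, we can fix $\rho$ so that the last expression is negative. Then we fix $t>0$ such that
$$
|K_t|<|B_2^+|\qquad\mbox{and}\qquad t\max_Q|\psi|<\rho/4.
$$
Let $\varphi=(x_N+t\psi)^+$ in $Q$, and $\varphi=0$ in $\overline B_2\setminus Q$. This function vanishes for $x_N\leq-\rho/4$. So it is continuous and, by (G), $\F(D^2\varphi)\geq0$ in $B_2$. All these choices are universal.

\smallskip
\noindent{\bf Step 3:} {\it Gluing.}

Let $\tau_0>0$ be the minimum of $t|\psi|$ on $Q\cap(\partial B_{1/2}\cup\partial B_2)$, and fix $\eta<1/8$ with $C_2\eta^\alpha\leq\tau_0$. By \eqref{linear}, and because $h_\eta=0$ in $\overline B_2\cap\{x_N\leq0\}$,
$$
\varphi\geq h_\eta\ \mbox{ on }\partial B_{1/2},\qquad\varphi\leq(x_N-\tau_0)^+\leq h_\eta\ \mbox{ on }\partial B_2.
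$$
Hence the function
$$
\tilde v=\left\{\begin{array}{cl}
\varphi & \mbox{in }B_{1/2}\\
\max\{\varphi,h_\eta\} & \mbox{in }B_2\setminus B_{1/2}\\
h_\eta & \mbox{in }\R^N\setminus B_2
\end{array}\right.
$$
is continuous. It belongs to $\U_{\mu\eta^2}$ by (G), used with $\varphi$ on $\partial B_{1/2}$ and with $h_\eta$ on $\partial B_2$. Moreover $\supp\tilde v\cap B_2\subset K_t$. The lemma follows with $v(x)=A\eta\,\tilde v(x/\eta)$ and $c_1=\eta^N(|B_2^+|-|K_t|)$.
\end{proof}

A set which is flat only in measure may have thin tentacles, on which the eigenfunction is comparatively large. The next lemma cuts them off, at the price of adding a thin shell and a thin slab.

\begin{lemma}\label{flatten}
For $\delta\in(0,1/10)$, let $K=\{|x|\leq1-3\delta,\ x_N\leq-2\delta\}$. There is $\ep=\ep(\delta,N,\lambda,\Lambda)>0$ with the following property. Let $\mu\leq\mu_0$, and let $u\in\U_\mu$ be continuous, with
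$$
|\{u>0\}\cap(B_1\setminus B_1^+)|\leq\ep.
$$
Then there is a continuous $h\in\U_\mu$ such that $h=u$ outside $B_1$, $h=0$ in $K$ and $\F(D^2h)+\mu h=0$ in $B_1\setminus K$.
\end{lemma}

\begin{proof}
The set $B_1\setminus K$ is a Lipschitz domain, so Lemma \ref{comp} provides a continuous $h\geq0$ with the three listed properties. By (G), to see that $h\in\U_\mu$ it is enough to prove that $h\geq u$ near $\partial B_1$.

Let $K'=\{|x|\leq1-2\delta,\ x_N\leq-\delta\}$, $S=\partial B_{1-\delta}$ and $M=\max_{K'}u$. By \eqref{diff} and Lemma \ref{comp},
$$
\sup_{B_{1-\delta}}u\leq2\max_Su\qquad\mbox{and}\qquad u\leq h+2M\ \mbox{ in }B_1\setminus K.
$$
For $x\in K'$, the ball $B_\delta(x)$ lies in $B_{1-\delta}\setminus B_1^+$. Hence \eqref{dens} gives
$$
M\leq2C_0\delta^{-N}\ep\,\big(\max_Sh+2M\big).
$$
On the other hand, $S\cup\partial K'$ is a compact subset of the connected open set $B_1\setminus K$. By the Harnack inequality, $\max_Sh\leq C_\delta\min_{\partial K'}h$. If $\ep$ is small enough, we conclude that $M\leq\min_{\partial K'}h$. So $u\leq h$ on the boundary of $B_1\setminus K'$ and, by Lemma \ref{comp}, in the whole of $B_1\setminus K'$.
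\end{proof}

\begin{proposition}\label{gain}
There is a universal $\ep_0>0$ such that, if $\Omega$ is a bounded $C^2$ domain, $r^2\lambda_1^+(\Omega)\leq\mu_0$ and $\beta_\Omega(x,r)<\ep_0$, then
$$
\big(|\Omega|-\ep_0r^N\big)^{2/N}\lambda_1^+(\Omega)\geq\fm.
$$
\end{proposition}

\begin{proof}
After a rigid motion and a dilation, $x=0$, $r=1$, $\mu:=\lambda_1^+(\Omega)\leq\mu_0$ and $|(\Omega\cap B_1)\triangle B_1^+|<\ep_0$. Let $c_2=2^{-N}c_1$. Fix $\delta$ so small that the set $K$ of Lemma \ref{flatten} satisfies $|B_1\setminus K|\leq|B_1^+|+c_2/2$, and let $\ep_0=\min\{\ep,c_2/4\}$.

We apply Lemma \ref{flatten} to $u=\phi_\Omega$. In the ball $B_{1/2}(-2\delta\mathbf e)\subset B_{1-3\delta}$, the resulting function $h$ vanishes in the lower half and solves the equation in the upper half. Lemma \ref{bump}, rescaled to this ball, gives $v\in\U_\mu$ which equals $\phi_\Omega$ outside $B_1$ and satisfies
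$$
|\supp v\cap B_1|\leq|B_1\setminus K|-c_2\leq|B_1^+|-c_2/2\leq|\Omega\cap B_1|-\ep_0.
$$
Thus $|\supp v|\leq|\Omega|-\ep_0$, and we conclude by Lemma \ref{support}(2).
\end{proof}

The last ingredient is purely geometric. For a measurable set $E$, let
$$
D_r(z)=r^{-N}\min\big\{|B_r(z)\cap E|,\ |B_r(z)\setminus E|\big\}.
$$
We will use De Giorgi's theorem in the following form, see \cite[Chapter 15]{Ma}. If $E$ has finite perimeter in an open ball $B$ and $0<|E\cap B|<|B|$, then $\lim_{r\to0}\beta_E(x,r)=0$ at some point $x\in B$.

\begin{lemma}\label{poincare}
There is $\theta=\theta(N,\ep_0)\in(0,1/4)$ such that every measurable set satisfying \eqref{nonflat} also satisfies
$$
D_r(z)\leq\frac1{2\theta\,|B_{2r}|}\int_{B_{2r}(z)}D_{\theta r}(y)\,dy\qquad\mbox{for all }z\in\R^N,\ 0<r\leq r_0.
$$
\end{lemma}

\begin{proof}
Suppose not. After rescaling, we find $\theta_j\to0$ and sets $E_j$, with $\beta_{E_j}(x,r)\geq\ep_0$ for all $x$ and all $r\leq1$, whose functions $D^j$ satisfy
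$$
\int_{B_2}D^j_{\theta_j}<2|B_2|\,\theta_jm_j,\qquad m_j:=D^j_1(0)>0.
$$
Let $f_j=\1_{E_j}$, and let $g_j$ be its convolution with a standard mollifier supported in $B_{\theta_j}$. In this proof the constants $C$ depend only on $N$. We have $|\nabla g_j|\leq C\theta_j^{-1}D^j_{\theta_j}$ and
$$
\int_{B_{\theta_j}(z)}\int_{B_{\theta_j}(z)}|f_j(x)-f_j(y)|\,dx\,dy\leq C\theta_j^{2N}D^j_{\theta_j}(z).
$$
We integrate the last inequality over $z\in B_2$. If $x\in B_1$ and $|x-y|<\theta_j$, the pair $(x,y)$ is counted for all $z$ in a ball of radius $\theta_j/2$. This yields $\int_{B_1}|f_j-g_j|\leq C\int_{B_2}D^j_{\theta_j}$. Therefore
$$
\int_{B_1}|\nabla g_j|\leq Cm_j,\qquad\int_{B_1}|f_j-g_j|\leq C\theta_jm_j.
$$
By the coarea formula, there is $t_j\in(1/4,3/4)$ such that $A_j=\{g_j>t_j\}$ has perimeter at most $Cm_j$ in $B_1$. Moreover $|(A_j\triangle E_j)\cap B_1|\leq C\theta_jm_j$. For large $j$, the relative isoperimetric inequality gives $(m_j/2)^{1-1/N}\leq Cm_j$, so that $m_j$ stays away from zero.

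By compactness in $BV$, a subsequence of $A_j$, and thus of $E_j$, converges in measure in $B_1$ to a set $A$ of finite perimeter in $B_1$, with $0<|A\cap B_1|<|B_1|$. By De Giorgi's theorem, $\beta_A(x,r)<\ep_0$ for some ball $B_r(x)\subset B_1$. Then $\beta_{E_j}(x,r)<\ep_0$ for large $j$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fractal}]
Let $\ep_0$ be given by Proposition \ref{gain}, and let $r_0^2=\mu_0/(2\fm)$.

\smallskip
\noindent{\bf Step 1:} {\it Nonflatness and perimeter.}

Let $\Omega_j$ be as in \eqref{approx}, so that $|\Omega_j|\to1$ and $\lambda_1^+(\Omega_j)\to\fm$. If $\beta_E(x,r)<\ep_0$ for some $r\leq r_0$, then Proposition \ref{gain} applies to $\Omega_j$ for large $j$. In the limit we get $(1-\ep_0r^N)^{2/N}\fm\geq\fm$, which is absurd. This proves \eqref{nonflat}.

By De Giorgi's theorem, $E$ has infinite perimeter in every open ball which meets $\Gamma(E)$. Notice that a connected open set disjoint from $\Gamma(E)$ is contained, up to a null set, either in $E$ or in its complement. In particular $\Gamma(E)\neq\emptyset$. The assertion on minimizing sequences now follows from Theorem \ref{exist}(2) and the lower semicontinuity of the perimeter.

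\smallskip
\noindent{\bf Step 2:} {\it Dimension.}

Let $\theta$ be given by Lemma \ref{poincare}, and define $\sigma$ by $\theta^\sigma=1/2$. Fix $x_0\in\Gamma(E)\cap B$ and $r\leq r_0$ such that $\overline{B_{5r}(x_0)}\subset B$. Put $s_n=\theta^nr$. By Lemma \ref{poincare} and Fubini's theorem, for every measurable set $X$,
\begin{equation}\label{iterate}
\int_XD_{s_n}\leq\frac1{2\theta}\int_{X+B_{2s_n}}D_{s_{n+1}}.
\end{equation}
Consider a finite cover of the compact set $\Gamma(E)\cap\overline{B_{5r}(x_0)}$ by open balls $B_{\rho_i}(y_i)$ with $\rho_i\leq r$. Let $n_i\geq0$ be defined by $s_{n_i+1}<\rho_i\leq s_{n_i}$, and set
$$
Y_n=\bigcup_{i:\,n_i=n}B_{5s_n}(y_i),\qquad X_0=B_r(x_0),\qquad X_{n+1}=(X_n\setminus Y_n)+B_{2s_n}.
$$
Let $l>\max_in_i$ and $z\in X_l$. Since $\sum_{j\geq n}2s_j<3s_n$, we have $B_{s_l}(z)\subset B_{5r}(x_0)$ and
$$
|z-y_i|\geq2s_{n_i}\geq\rho_i+s_l\qquad\mbox{for every }i.
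$$
So $B_{s_l}(z)$ does not meet $\Gamma(E)$, and $D_{s_l}(z)=0$.

We now apply \eqref{iterate} to $X_n\setminus Y_n$ for $n=0,\dots,l-1$. Using $D_{s_n}\leq|B_1|$ on $Y_n$ and $(2\theta)^{-n}=(r/s_n)^{1-\sigma}$, we obtain
$$
\int_{X_0}D_r\leq|B_1|\sum_{n=0}^{l-1}(2\theta)^{-n}|Y_n|\leq C(N,\theta)\,r^{1-\sigma}\sum_i\rho_i^{N-1+\sigma}.
$$
The left-hand side does not depend on the cover, and it is positive because $x_0\in\Gamma(E)$. Hence $\mathcal H^{N-1+\sigma}(\Gamma(E)\cap B)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lap}]
By convexity and homogeneity, $\F(X)=\max_{A\in\mathcal K}\tr(AX)$, where $\mathcal K=\partial\F(0)$ is a compact set of positive definite matrices, invariant under orthogonal conjugation.

If $\mathcal K$ consists of multiples of the identity, then $\F$ is a function of the trace. In this case $\lambda_1^+$ is a fixed multiple of the first Dirichlet eigenvalue of the Laplacian, and the classical Faber--Krahn inequality applies.

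Otherwise, some $A\in\mathcal K$ has eigenvalues $a_1\leq\dots\leq a_N$ with $a_1<a_N$. If $X\neq0$ is traceless, with eigenvalues $e_1\leq\dots\leq e_N$, then $e_1<e_N$ and
$$
\F(X)\geq\sum_ia_ie_i=\frac1{2N}\sum_{i,j}(a_i-a_j)(e_i-e_j)>0.
$$
So $\F$ is not a function of the trace, it satisfies \eqref{F3}, and balls are not optimal by Theorem \ref{fractal}.
\end{proof}

\end{document}
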